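\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\def\bbr{{\mathbb R}}
\def\bbc{{\mathbb C}}
\def\bbz{{\mathbb Z}}
\def\bbh{{\mathbb H}}
\def\bbe{{\mathbb E}}
\def\bbp{{\mathbb P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\var}{Var}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\pf}{\noindent{\bf Proof}\par}
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\title{Skew Young tableaux and the Tracy--Widom distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marchal proved that the entries on the edge of a large random square Young tableau have Tracy--Widom fluctuations. We show that the same holds along every side of every polygonal skew shape. More generally, it holds along any straight edge of an arbitrary skew shape, provided that the mean profile of this edge is strictly convex. The proof uses rectangles, and hence the Jacobi ensemble, as barriers at all scales.
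\end{abstract}

\section{Statement of the results}

We label the cells of $\bbz^2$ by their row $i$, increasing southwards, and their column $j$. A skew shape $S$ is a translate of the difference $\lambda/\mu$ of two Young diagrams. A Young tableau of shape $S$ is a bijection $X:S\to\{1,\ldots,|S|\}$ which increases along rows and columns. We always choose $X$ uniformly at random.

For rectangles, Pittel and Romik \cite{pitt} found the limit surface of $X$, and Marchal \cite{mar} related the diagonals to the Jacobi ensemble. He deduced that the entries on the edge of an $n\times n$ square have Tracy--Widom fluctuations of order $n^{4/3}$. We extend this theorem to skew shapes. Let $A_1>A_2>\ldots$ be the Airy point process, so that $TW=A_1$ has the GUE Tracy--Widom distribution.

\begin{thm}
Fix a skew shape $S$ and a point $p$ of its boundary which is not a corner. Let $X^{(n)}$ be a uniform Young tableau on the shape obtained by replacing each cell of $S$ by an $n\times n$ square. Let $\omega_n$ be a cell adjacent to the boundary of this shape, with $\omega_n/n\to p$. There is a constant $r(p)\neq0$ such that
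$$
\frac{r(p)\left(X^{(n)}_{\omega_n}-\bbe X^{(n)}_{\omega_n}\right)}{n^{4/3}}\stackrel{law}{\to}TW-\bbe\,TW,
$$
and all moments converge.
\end{thm}

In fact only the edge under study has to be straight. In the next two results, $L$ is fixed, $(S_n)$ is any sequence of skew shapes contained in $[-Ln,Ln]^2$, and $X^{(n)}$ is a uniform Young tableau of shape $S_n$. We place the edge on row $1$, which need not be the first row of $S_n$.

\begin{thm}
Let $J$ be an open interval such that $(1,j)\in S_n$ and $(0,j)\notin S_n$ whenever $j/n\in J$. Assume that for every $x\in J$,
\begin{equation}\label{prof}
\bbe X^{(n)}_{1,\floor{xn}}/|S_n|\to\gamma(x),
\end{equation}
where $\gamma$ is strictly convex. Then $\gamma$ is analytic, with $\gamma'>0$ and $\gamma''>0$. If $j_n/n\to x\in J$, then for every $k\geq1$,
$$
\left(\frac{\bbe X^{(n)}_{i,j_n+i-1}-X^{(n)}_{i,j_n+i-1}}{\sigma\,|S_n|\,n^{-2/3}}\right)_{1\leq i\leq k}
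\stackrel{law}{\to}(A_i-\bbe A_i)_{1\leq i\leq k},
\qquad \sigma=\left(\frac{\gamma'(x)^4}{2\gamma''(x)}\right)^{1/3},
$$
and all moments converge.
\end{thm}

Strict convexity cannot be dropped. For instance, a row which is disconnected from the rest of the shape has an affine profile and gaussian fluctuations. On the other hand, strict convexity is automatic when the edge lies on a block of identical rows, whatever the rest of the shape may be.

\begin{thm}
Let $a,b>0$. Assume that each of the rows $1,\ldots,\floor{an}$ of $S_n$ consists of the columns $1,\ldots,m_n$, where $m_n\geq bn$, and that $(0,j)\notin S_n$ for $j\leq bn$. Then every subsequential limit in \eqref{prof} is strictly convex on $(0,b)$. Consequently, if $j_n/n\to x\in(0,b)$, the variance of $X^{(n)}_{1,j_n}$ is of order $n^{8/3}$ and
$$
\frac{\bbe X^{(n)}_{1,j_n}-X^{(n)}_{1,j_n}}{\bigl(\var X^{(n)}_{1,j_n}\bigr)^{1/2}}\stackrel{law}{\to}\frac{TW-\bbe\,TW}{(\var TW)^{1/2}}.
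$$
\end{thm}

For rectangles, the Tracy--Widom limit follows from \cite{mar} and the results of \cite{john,hol} on the Jacobi ensemble. For ordinary shapes ($\mu=\emptyset$), Gorin and Rahman \cite{gor} found an explicit correlation kernel. Borga, Boutillier, F\'eray and M\'eliot \cite{bor} derived from it the limit surface and the local limit in the bulk, and Raposo \cite{rap} obtained the global fluctuations by other means. No such kernel is available for general skew shapes. Their limit surfaces were studied in \cite{sun,gord}, but we know of no earlier theorem on their edge fluctuations. The closest result is that of Aggarwal and Huang \cite{agg} on lozenge tilings of polygons, which requires a genericity assumption on the limit shape.

Following \cite{mar}, we work with real entries.

\medskip\noindent
{\bf Definition}. A continuous tableau of shape $S$ with values in $[\alpha,\beta]$ is a map $Y:S\to[\alpha,\beta]$ which increases along rows and columns. These maps form a polytope, which we equip with the uniform measure. Unless otherwise stated, $[\alpha,\beta]=[0,1]$.
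\medskip

We show that $Y$ obeys a maximum principle with respect to all rectangles at once. This forces it to be very close, at small scales, to the limit surface of a rectangle with random parameters. We then prove that these parameters are concentrated.

Several ideas are borrowed. Cluster swapping is due to Sheffield \cite{shef}. The complex Burgers equation comes from Kenyon and Okounkov \cite{ko}, and our analysis of it is inspired by \cite{des,ast}. Section 4 follows Savin's improvement of flatness scheme \cite{sav}, with a planar Harnack argument in the spirit of Serrin \cite{ser}. The final comparison in a thin window is that of \cite{agg}.

Section 2 contains the probabilistic tools. The edge is studied at the macroscopic scale in Section 3 and at small scales in Section 4. The theorems are proved in Section 5, and Section 6 gathers a few remarks.

\section{Comparison with rectangles}

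The letters $c,C$ denote positive constants. We put
$$
\delta=1/200,\qquad \Lambda=n^{14\delta},
$$
and we give the cell $(i,j)$ the coordinates $x=(j-i)/n$ and $u=i/n$. For a set of cells $D$, let $\partial D$ be the set of cells outside $D$ which are adjacent to $D$.

We draw the diagrams $\lambda,\mu$ of $S_n$ inside the box $[-Ln,Ln]^2$, starting from its north-west corner. The complement of a shape $\lambda/\mu$ has a north-west part, made of $\mu$ and of the cells outside the quadrant, and a south-east part. We extend a continuous tableau by the value $\alpha$ immediately to the left of each row and by $\beta$ immediately to the right. We put $-\infty$ on the rest of the north-west part and $+\infty$ on the rest of the south-east part. The polytope is then defined by monotonicity along the lattice edges having an endpoint in the shape.

The height function is
$$
H(d,t)=\max\{i:\ Y_{i,i+d}\leq t\}\quad(0\leq t<1),\qquad H(d,1)=H(d,1-).
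$$
It is nondecreasing in $t$, and $H(d,t)-H(d+1,t)\in\{0,1\}$.

\subsection{The law of the height function}

The first assertion below is of a kind familiar for dimer models, see for instance \cite{ken}.

\begin{lem}\label{ber}
For every skew shape, $H=H(d,t)$ is distributed as a constant plus a sum of independent Bernoulli variables. If $\bbp(|H-h_0|>W)\leq e^{-K}$ for some reals $h_0$, $W$ and $K\geq32$, then
$$
\var H\leq C(K+W^2/K).
$$
\end{lem}

\pf
Let $m$ be the number of rows of $\lambda$. The entries not exceeding $t$ fill a shape $\pi/\mu$. Put $I=\{\pi_i-i:\ i\leq m\}$. Up to an additive constant, $H$ is the number of points of $I$ in $[d,\infty)$. By Aitken's formula \cite[Corollary 7.16.3]{stan}, the probability of $I$ is proportional to the product of the maximal minors indexed by $I$ of the matrices
$$
A_{i,y}=\frac{t^{y-\mu_i+i}}{(y-\mu_i+i)!},\qquad B_{y,i}=\frac{(1-t)^{\lambda_i-i-y}}{(\lambda_i-i-y)!}
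\qquad(\lambda_1>y\geq-m),
$$
and these minors are nonnegative. By the Cauchy--Binet formula, we must show that $\det(AD_zB)\neq0$ for $z\notin(-\infty,0]$, where $D_z$ multiplies the coordinates $y\geq d$ by $z$. By approximation and Hurwitz's theorem, we may assume that the maximal minors are positive. A nonzero real vector then has at most $m-1$ sign changes if it is in the range of $B$, and at least $m$ if it is in the kernel of $A$ \cite[Chapter 5]{kar}.

Suppose that $AD_zf=0$, with $f\neq0$ in the complex range of $B$. The mean over $\vartheta$ of the number of sign changes of $\re(e^{i\vartheta}f)$ is $1/\pi$ times the sum of the angles between consecutive nonzero coordinates of $f$. Passing from $f$ to $D_zf$ changes at most one angle, by less than $\pi$. So this mean cannot go from at most $m-1$ to at least $m$, which is a contradiction.

Now let $V=\var H$ and let $H'$ be an independent copy of $H$. For $0\leq s\leq2$, the quantity
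$$
\bbe e^{s(H-H')}=\prod_l\bigl(1+2p_l(1-p_l)(\cosh s-1)\bigr)
$$
lies between $e^{s^2V/2}$ and $e^{2s^2V}$. If $V\geq K/8$, choose $s\leq1$ with $s^2V=K/8$. The Cauchy--Schwarz inequality gives
$$
e^{K/16}\leq e^{2sW}+(2e^{-K})^{1/2}e^{4s^2V}=e^{2sW}+\sqrt2 .
$$
Hence $sW\geq K/64$, that is, $V\leq512\,W^2/K$.
\eop

\subsection{Rectangles and ellipses}

Call a smooth function $h(x,t)$ admissible if $h_t>0$ and $-1<h_x<0$. Its complex slope is the point $\xi$ of the upper half-plane $\bbh$ defined by
\begin{equation}\label{slope}
\pi\,dh=\im\xi\,dt-\arg\xi\,dx .
\end{equation}
A direct computation shows that the Burgers equation $\xi_t+\xi\xi_x=0$ is equivalent to the quasilinear elliptic equation
$$
\mathcal Lh:=h_{tt}+2\re\xi\,h_{xt}+|\xi|^2h_{xx}=0 .
$$

Let $R=[1,an]\times[1,bn]$. For $-a<x<b$, put
\begin{gather}
\Delta(x,t)=4ab\,t(1-t)-(x-(b-a)t)^2,\label{ell}\\
h^R(x,t)=\max(0,-x)+\int_0^t\frac{\sqrt{\Delta_+(x,s)}}{2\pi s(1-s)}\,ds .\nonumber
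\end{gather}
The tangents to the ellipse $\{\Delta=0\}$ are the lines $x-t\xi=z$ with $z(z+\xi-b+a)=ab$. For $(x,t)$ inside the ellipse, this quadratic equation in $\xi$ has a root with imaginary part $\sqrt\Delta/(2t(1-t))$. This root solves the Burgers equation, and on the lower arc it is real with the sign of $x$. It is therefore the complex slope of $h^R$.

We also allow $R$ to be translated and to carry any interval of values $[\alpha,\beta]$, and we transform $h^R$ accordingly. Every ellipse arises in this way, and a translation along the diagonal adds a constant to $h^R$. The sides and the position of $R$ are rounded to integers, and $\alpha,\beta$ to multiples of $1/n$. This causes errors of order $1/n$.

By \cite[Theorems 3 and 4]{mar}, the $k$ entries on the diagonal $j-i=d$ of $[1,an]\times[1,bn]$ have a density proportional to
\begin{equation}\label{jac}
\prod_{l<l'}(t_l-t_{l'})^2\prod_lt_l^A(1-t_l)^B,\qquad A=|d|,\quad B=|(b-a)n-d|,
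\end{equation}
and $2k+A+B=(a+b)n$.

\begin{lem}\label{rig}
Let $a,b$ stay in a compact subset of $(0,\infty)$, let $x=d/n$, and let $(\log n)^3\leq\kappa\leq\sqrt n$. For $n$ large, the following holds for the shape $R$.

(i) For all $d,t$, we have $\bbp(|H(d,t)-nh^R(x,t)|>\kappa)\leq e^{-c\kappa}$.

(ii) Let $t=g(x)$ be the lower arc of the ellipse. If $x/b$ stays in a compact subset of $(0,1)$, then $\bbp\bigl(Y_{1,1+d}<g(x)-(\kappa/n)^{2/3}\bigr)\leq e^{-c\kappa}$.
\end{lem}

\pf
Let $p_l$ be the orthonormal polynomials for the weight in \eqref{jac}, and put $\psi_l=t^{A/2}(1-t)^{B/2}p_l$. In the variable $s=\log(t/(1-t))$, Jacobi's equation reads $\psi_l''+q_l\psi_l=0$, where
$$
4q_l=M_l^2\,t(1-t)-A^2(1-t)-B^2t,\qquad M_l^2=(2l+A+B+1)^2-1 .
$$
Replacing $M_l$ by $2k+A+B$ turns $4q_l$ into $n^2\Delta$.

We first count the zeros of $p_k$. The function $q=q_k$ is unimodal and at most $Cn^2$. On the interval $\{q\geq1\}$, the phase defined by $\tan\vartheta=\sqrt q\,\psi_k/\psi_k'$ satisfies $|\vartheta'-\sqrt q|\leq|q'|/(4q)$, and this error has integral $O(\log n)$. Where $q<1$, consecutive zeros are at distance at least $\pi$. There are no zeros with $|s|>C\log n$, because $|p_k'/p_k|\leq Cn^2$ at $t=0$ and $t=1$. Hence the number of zeros below $s$ is $\pi^{-1}\int_{-\infty}^s\sqrt{q_+}+O(\log n)$. The integrand increases with $M_k$, and $\pi^{-1}\int_\bbr\sqrt{q_+}=(M_k-A-B)/2$. So replacing $q$ by $n^2\Delta/4$ costs at most $1/2$, and $p_k$ has $n(h^R(x,t)-h^R(x,0))+O(\log n)$ zeros below $t$.

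The ensemble \eqref{jac} is determinantal, its kernel being the projection $\Pi$ of $L^2[0,1]$ on the span of $\psi_0,\ldots,\psi_{k-1}$. Let $T$ be the multiplication by $t$, and let $T_0=\Pi T\Pi+\Pi^\perp T\Pi^\perp$. Then $T-T_0$ has rank $2$, and the eigenvalues of the first block of $T_0$ are the zeros of $p_k$. The resolvents of $T$ and $T_0$ at $t_0+iy$ differ by at most $C\min(1/y,1/y^2)$ in trace norm. Integrating over $y\geq n^{-10}$, we get
$$
\|\varphi(T)-\varphi(T_0)\|_{\rm tr}\leq C\log n,\qquad \varphi(t)=\pi^{-1}\operatorname{arccot}(n^{10}(t-t_0)).
$$
The sum $\sum\varphi(t_l)$ has mean $\operatorname{tr}\Pi\varphi(T)$ and variance $\|\Pi^\perp\varphi(T)\Pi\|_{HS}^2$. It is thus within $O(\log n)$, in $L^2$, of the same sum over the zeros of $p_k$. Taking $t_0=t\pm n^{-5}$ shows that $|H(d,t)-nh^R(x,t)|\leq C\log n$ with probability at least $1-e^{-32}$. By Lemma \ref{ber}, $\var H=O(\log^2n)$, and Bernstein's inequality gives (i).

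For (ii), put $w=(\kappa/n)^{2/3}$ and let $l<k$. Then $q_l\leq n^2\Delta/4$. So for $t<g(x)$, the function $|\psi_l|$ is increasing and convex in $s$. Moreover $q_l\leq-cn^2w$ on $[g(x)-w,g(x)-w/2]$, so that $|\psi_l|$ is multiplied by at least $\cosh(c\kappa)$ across this interval. As $\|\psi_l\|_2=1$, we get $\psi_l^2\leq Cw^{-1}e^{-c\kappa}$ on $[0,g(x)-w]$. It remains to integrate and to sum over $l<k$.
\eop

\subsection{Good tableaux}

For a rectangle $R$ with its interval of values, let $Y^R$ be the uniform continuous tableau. Let $Y^R_-(\omega)$ and $Y^R_+(\omega)$ be the quantiles of $Y^R(\omega)$ of orders $e^{-\Lambda}$ and $1-e^{-\Lambda}$. We say that a continuous tableau $Y$ of shape $S_n$ is {\em good} if it has the following properties.

\begin{itemize}
\item[(G1)] For every rectangle $R\subset[-n^2,n^2]^2$ with $\alpha,\beta\in n^{-1}\bbz\cap[-n,n]$, and every $D\subset R\cap S_n$,
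\begin{align*}
Y\leq Y^R_-\text{ on }\partial D\ &\Longrightarrow\ Y\leq Y^R_+\text{ on }D,\\
Y\geq Y^R_+\text{ on }\partial D\ &\Longrightarrow\ Y\geq Y^R_-\text{ on }D.
\end{align*}
\item[(G2)] If $E$ is the set of cells of $S_n$ with $(x,u)$ in a product of intervals, the average of $Y$ over $E$ is within $\sqrt{2\Lambda/|E|}$ of its expectation under the uniform measure.
\item[(G3)] Every interval $I\subset[0,1]$ contains at most $|S_n||I|+n^{3/2}$ entries.
\end{itemize}

\begin{prop}\label{good}
Let $Y$ be uniform of shape $S_n$.

(i) For $n$ large, $Y$ is good with probability at least $1-e^{-\Lambda/2}$.

(ii) Let $D\subset R\cap S_n$, and condition $Y$ and $Y^R$ on their values outside $D$. If $Y\leq Y^R$ on $\partial D$, then $Y$ is stochastically smaller than $Y^R$ on $D$. The same holds with the roles exchanged.
\end{prop}

\pf
Take $Y$ and $Y^R$ independent. Join two adjacent cells $\omega<\omega'$ of $R\cap S_n$ if $\max(Y,Y^R)(\omega)>\min(Y,Y^R)(\omega')$. Call a subset of $R\cap S_n$ exchangeable if swapping $Y$ and $Y^R$ on it yields two tableaux. A set is exchangeable if and only if it is a union of exchangeable clusters, and a swap does not modify the clusters. So swapping the cluster of a given cell, when it is exchangeable, preserves the measure.

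If $Y\leq Y^R$ on $\partial D$, then $D\cap\{Y>Y^R\}$ is exchangeable, since the swap produces the minimum and the maximum on $D\cup\partial D$. Given the unordered pairs of values, the cells of $D$ which are not in an exchangeable cluster contained in $D$ thus satisfy $Y\leq Y^R$. On the remaining cells of $D$, the two tableaux have the same law. This proves (ii).

Suppose that $Y$ violates (G1) for $R$, and that $Y^R$ lies everywhere between its quantiles. The latter event is independent of $Y$ and has probability at least $1/2$. By the above, some cell $\omega$ with $Y(\omega)\notin[Y^R_-(\omega),Y^R_+(\omega)]$ has an exchangeable cluster. After the swap, it is $Y^R(\omega)$ which lies outside this interval. So $Y$ violates (G1) for $R$ with probability at most $4|R|e^{-\Lambda}$. There are polynomially many rectangles.

For (G2), write $Y=\Phi(G)$, where $\Phi$ is the gaussian distribution function. Then $G$ is a standard gaussian vector conditioned to lie in a convex cone. Its law is thus a $1$-Lipschitz image of the gaussian measure \cite{caf}. The average over $E$ is an $|E|^{-1/2}$-Lipschitz function of $G$, so each of the polynomially many sets $E$ fails with probability at most $2e^{-\Lambda}$.

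Finally, the set of entries is a sample of independent uniform variables, and (G3) follows from the Dvoretzky--Kiefer--Wolfowitz inequality.
\eop

\section{The limit shape near the edge}

Until the end of Section 5.1 we assume the hypotheses of Theorem 2. After a translation, $j_n=1$ and the point under study is $0\in J$. Put $h_n(x,t)=H(\floor{nx},t)/n$. It suffices to argue along subsequences, so we assume that the deterministic functions $h_n(\cdot,0)$ and $h_n(\cdot,1)$ converge. We write
$$
B_r=\{(x,u):\ |x|\leq r,\ 0<u\leq r^3\},
$$
and we use the same notation for the corresponding set of cells.

\subsection{The surface attached to an analytic arc}

Let $g$ be real analytic near $0$, with $g'(0)=1/v>0$ and $g''(0)>0$. For complex $\xi$ near $v$, let $\zeta(\xi)$ solve $\xi g'(\zeta)=1$, and put $f(\xi)=\zeta-\xi g(\zeta)$. The tangents to the graph of $g$ are the lines $x-t\xi=f(\xi)$, and $f''=g'(\zeta)^3/g''(\zeta)$. Conversely, every real analytic $f$ with $f''(v)>0$ and $f(v)=vf'(v)$ comes from such a $g$.

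Let $F$ be a real primitive of $f(\xi)/\xi$. For $\xi\in\bbh$ near $v$, define three reals $x,t,u$ by
\begin{equation}\label{par}
x-t\xi=f(\xi),\qquad \pi u=\im\bigl[t\xi-x\log\xi+F(\xi)\bigr].
\end{equation}
The first equation says that $\xi$ and $\bar\xi$ are critical points of the bracket. In particular, $\pi\,du=\im\xi\,dt-\arg\xi\,dx$. Integrating the derivative of the bracket from $\bar\xi$ to $\xi$ shows that $u/(\im\xi)^3$ is, like $x$ and $t$, an analytic function of $\re\xi$ and $(\im\xi)^2$. Its value at $v$ is $f''(v)/(3\pi v)$.

By the inverse function theorem, $t=U_g(x,u)$, where $U_g$ is analytic in $(x,u^{2/3})$ near the origin. It is also analytic in any parameters on which $g$ depends analytically. We have $U_g(x,0)=g(x)$ and, on $B_r$,
\begin{equation}\label{du}
\partial_uU_g=\frac\pi{\im\xi}=\pi\sigma_g\Bigl(\frac{3\pi u}2\Bigr)^{-1/3}(1+O(r)),
\qquad\sigma_g=\Bigl(\frac{g'(0)^4}{2g''(0)}\Bigr)^{1/3}.
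\end{equation}
If $g$ is an arc of the ellipse of a rectangle $R$ whose first row is row $1$, then $U_g(x,\cdot)$ is the inverse of $h^R(x,\cdot)$.

Let a dot denote the derivative with respect to a parameter. Then $\dot F'(\xi)=-\dot g(\zeta(\xi))$, and \eqref{par} gives $\dot U_g=-\im\dot F(\xi)/\im\xi$. Hence, on $B_r$,
\begin{equation}\label{vari}
\dot U_g(x,u)=\frac12\int_{-1}^1\dot g(\zeta_w)\,dw,
\qquad \zeta_w=\zeta(\re\xi-iw\im\xi)=x+iwc_gu^{1/3}+O(r^2),
\end{equation}
where $c_g=(3\pi g'(0)^2/g''(0)^2)^{1/3}$.

The aim of this section is the following.

\begin{prop}\label{macro}
The function $\gamma$ is analytic near $0$, with $\gamma'(0)>0$ and $\gamma''(0)>0$. For $r$ small enough, $\max_{B_r}|Y-U_\gamma|\to0$ as $n\to\infty$, uniformly over good tableaux. In particular, $B_r\subset S_n$ for $n$ large.
\end{prop}

\subsection{Smooth approximations}

Fix a sequence of good tableaux. By (G3) and the Lipschitz property in $x$,
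$$
0\leq h_n(x,t')-h_n(x,t)\leq C\sqrt{t'-t}+o(1)\qquad(t<t').
$$
So a subsequence of $h_n$ converges uniformly to a continuous function $h$.

\begin{lem}\label{visc}
Let $p\in\bbr\times(0,1)$ and let $\varphi$ be admissible near $p$. If $h-\varphi$ has a local maximum at $p$, then $\mathcal L\varphi(p)\geq0$. If it has a local minimum at $p$, then $\mathcal L\varphi(p)\leq0$.
\end{lem}

\pf
Take $p$ as the origin. Let $\xi_0\in\bbh$, $\xi_1\in\bbc$ and $K>|\xi_1|^2$. The real lines $x-t\xi=z$ with
$$
Kz^2=(\xi-\xi_0-\xi_1z)(\xi-\bar\xi_0-\bar\xi_1z)
$$
are the tangents to an ellipse around $p$. Its complex slope satisfies $\xi=\xi_0$ and $\xi_x=\xi_1$ at $p$. So every admissible $2$-jet which solves the equation at $p$ is the $2$-jet of some $h^R$.

Suppose that $h-\varphi$ has a local maximum at $p$ and that $\mathcal L\varphi(p)<0$. Adding to $\varphi$ a positive multiple of $|\cdot-p|^2$, we obtain such a jet. Hence $h-h^R$ has a strict local maximum at $p$ for some $R$. After translating $R$ along the diagonal, we have $h>h^R$ at $p$ and $h<h^R$ on the boundary of a small disc around $p$.

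Let $D$ be the set of cells in the image of this disc under $(x,t)\mapsto(x,h^R(x,t))$. By Lemma \ref{rig}, for $n$ large, $Y\geq Y^R_+$ on $\partial D$, and $0<Y^R_+<1$ on $D\cup\partial D$. No cell of $D$ is north-west of $S_n$, for otherwise $\partial D$ would contain such a cell. Those south-east of $S_n$ satisfy $Y\geq Y^R_+$. So (G1), applied to $D\cap S_n$, gives $Y\geq Y^R_-$ on $D$. This implies $h(p)\leq h^R(p)$, a contradiction. The other case is symmetric.
\eop

For $|x|\geq2L$, the function $h$ does not depend on $t$. Its slope is $-1$ on the left and $0$ on the right. We modify it outside $[-3L,3L]$ so that $h+x/2$ has period $6L$. Lemma \ref{visc} remains true, because it is void where $h$ is locally independent of $t$. Integrals in $x$ are now taken over one period.

\begin{lem}\label{app}
The function $h$ is the uniform limit of admissible solutions $h^k$ of $\mathcal Lh^k=0$, smooth on $\bbr\times[0,1]$, with $h^k+x/2$ periodic. They depend only on $h(\cdot,0)$ and $h(\cdot,1)$. In particular, $h_n\to h$ uniformly over good tableaux.
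\end{lem}

\pf
Approximate $h(\cdot,0)$ and $h(\cdot,1)$ within $1/k$ by smooth functions $\varphi_0<\varphi_1$ with the same periodicity and with slopes in $(-1,0)$. We solve the Dirichlet problem by the method of continuity, starting from the data $-x/2$ and $1-x/2$. By the standard theory \cite[Chapters 13 and 17]{gt}, it suffices to confine the gradient of a solution to a compact set of admissible values.

Both partial derivatives of a solution satisfy the maximum principle, so we only need to bound the $t$-derivative on the boundary. For $K$ large and all $A>0$, $0<A'<1$, the functions
$$
\varphi_0(x)+K^{-1}\log(1+At),\qquad\varphi_0(x)-K^{-1}\log(1-A't)
$$
are respectively a strict supersolution and a strict subsolution. For $A$ large and $A'$ small they enclose the boundary data, hence the solution. So the $t$-derivative lies in $[A'/K,A/K]$ at $t=0$. The side $t=1$ is similar. This constructs $h^k$.

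For $A$ large and then $\eta>0$ small, $h^k-\eta e^{At}$ is an admissible strict supersolution. By Lemma \ref{visc}, $h-h^k+\eta e^{At}$ attains its maximum on the boundary. Letting $\eta\to0$ and arguing symmetrically, we get $|h-h^k|\leq1/k$.
\eop

Let $\xi^k$ be the complex slope of $h^k$. Let $\mathcal O$ be the open set of points of $\bbr\times(0,1)$ near which $h$ is admissible and is the $C^\infty$ limit of a subsequence of $(h^k)$. On $\mathcal O$, the complex slope $\xi$ of $h$ solves the Burgers equation.

\begin{lem}\label{comp}
(i) If $p_m\to p\in\bbr\times(0,1)$, $k_m\to\infty$ and $\xi^{k_m}(p_m)\to\xi_0\in\bbh$, then $p\in\mathcal O$ and $\xi(p)=\xi_0$. The same holds if $p_m\in\mathcal O$, $p_m\to p$ and $\xi(p_m)\to\xi_0\in\bbh$.

(ii) As $\eta\to0$, uniformly for $|x-x'|\leq C\eta$ and $t$ in a compact subset of $(0,1)$,
$$
h(x,t+\eta)-h(x,t)=h(x',t+\eta)-h(x',t)+o(\eta).
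$$
\end{lem}

\pf
Write $\xi^k=a+ib$. The Burgers equation gives
$$
b|\xi^k_x|^2=a_tb_x-a_xb_t=(ba_t)_x-(ba_x)_t .
$$
Multiply by $\chi^2$, where $\chi=t(1-t)$, integrate by parts and use the Cauchy--Schwarz inequality. Since $b=\pi h^k_t$, we obtain, uniformly in $k$,
\begin{equation}\label{ener}
\iint\chi^2\,b\,|\xi^k_x|^2\leq4\iint\chi'^2\,b\leq C .
\end{equation}
So $G_k(t)=(\int b|\xi^k_x|^2dx)^{1/3}$ is bounded in $L^3_{loc}(0,1)$. Integrating $(b^{3/2})_x$ gives
\begin{equation}\label{hold}
|b(x,t)-b(x',t)|\leq2|x-x'|^{1/3}G_k(t).
\end{equation}
A weak limit $G$ of $G_k$ satisfies $\int_t^{t+\eta}G=o(\eta^{2/3})$ locally uniformly, and (ii) follows.

By \eqref{ener} and \eqref{hold}, each of the intervals $(\eta,2\eta)$ and $(1-2\eta,1-\eta)$ contains a time at which $\sup_xb\leq C(\eta)$. By the maximum principle, $b$ is bounded on compact substrips, uniformly in $k$.

To prove (i), put $\Psi=A\im\xi^k-\re((\xi^k)^2)-1$ with $k=k_m$. Take $A$ so large that $\Psi(p_m)\geq1$. Near $p$, the inequality $\Psi\geq0$ confines $\xi^k$ to a fixed compact subset of $\bbh$. So \eqref{ener} bounds the Dirichlet integral of $\Psi_+$ near $p$. Hence there is a circle centred at $p_m$, with radius bounded below, on which $\Psi_+$ oscillates by at most $1/2$.

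Now $\Psi$ is the real part of a solution of $w_t+\xi^kw_x=0$, so it obeys the maximum and minimum principles. Its maximum on the circle is therefore at least $1$. Thus $\Psi\geq1/2$ on the circle, and then on the disc. On this disc the equation of $h^k$ is uniformly elliptic. The interior estimates \cite[Chapters 6 and 12]{gt} give the first assertion of (i). The second follows by a diagonal choice of $k_m$.
\eop

\subsection{Proof of Proposition \ref{macro}}

By \eqref{prof}, (G2) and monotonicity, row $1$ of a good tableau converges to $\gamma$ locally uniformly on $J$. Being nondecreasing and strictly convex, $\gamma$ is increasing, with values in $(0,1)$.

\medskip\noindent{\em Step 1: for $x\in J$, we have $h(x,t)=0$ if $t\leq\gamma(x)$, and $h(x,t)>0$ otherwise.}

The first assertion is clear. Suppose that $h(x,t)=0$ with $t>\gamma(x)$. Choose $x<x'<x''$ with $\gamma(x'')<t$. For $\varepsilon<x'-x$ and $n$ large, row $\floor{\varepsilon n}$ exceeds $t$ to the right of column $nx'$.

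Let $R$ consist of the rows $1,\ldots,\floor{\varepsilon n}$ and of the columns between $nx'$ and $nx''$. Take $\alpha,\beta$ slightly smaller than $\gamma(x'),\gamma(x'')$. Apply (G1) to $R\cap S_n$ deprived of the last row of $R$. We get $Y\geq Y^R_-$ on row $1$. By \eqref{ell}, the limit profile of the first row of $R$ becomes affine as $\varepsilon\to0$. So $\gamma$ lies above its chord on $[x',x'']$, which contradicts strict convexity.

\medskip
Put $t_0=\gamma(0)$ and $p_0=(0,t_0)$. Let $\ell(x)=t_0+x/v$ be a supporting line of $\gamma$ at $0$. Then $0<v<\infty$. Fix a closed disc $N\subset J\times(0,1)$ centred at $p_0$. By Step 1, $\mathcal O\cap N$ lies strictly above the graph of $\gamma$.

\medskip\noindent{\em Step 2: there are points $p\in\mathcal O$ tending to $p_0$ with $\xi(p)\to v$.}

Fix a small $r$ and let $Q=\{|x|\leq r,\ |t-\ell(x)|\leq\eta\}$. For $\eta$ small, $h$ vanishes on the bottom and on the lateral sides of $Q$. Lemma \ref{comp} (ii), with $x'=x+v\eta$, gives $\max_Qh=o(\eta)$. Choose a smooth positive function $\varphi$ on $[-\eta,\eta]$ such that
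$$
0<\varphi'\leq4\max_Qh/\eta,\qquad\varphi(\eta/2)<h(0,t_0+\eta/2),\qquad\varphi(\eta)>\max_Qh .
$$
Then $h-\varphi(t-\ell(x))$ is negative on the boundary of $Q$ and positive somewhere inside. So for $k$ large, $h^k-\varphi(t-\ell(x))$ has an interior maximum, at which
$$
\xi^k=\pi\varphi'\,\bigl(\cot(\pi\varphi'/v)+i\bigr).
$$
For fixed $\eta$, these values stay in a compact subset of $\bbh$. By Lemma \ref{comp} (i), there is $p\in\mathcal O\cap Q$ at which $\xi$ has the same form. As $\eta\to0$ we have $\varphi'\to0$, hence $\xi(p)\to v$. Also $p\to p_0$, by strict convexity.

\medskip\noindent{\em Step 3: reflection.}

For $p=(x,t)\in\mathcal O$, put $z=x-t\xi$ and $\Gamma(p)=(\xi,z)$. Since $\im z=-t\im\xi$, the point $p$ is a smooth function of $\Gamma(p)$, so $\Gamma$ is an embedding. Both $d\xi$ and $dz$ are multiples of $dx-\xi\,dt$, so its image is a complex curve.

Put $q_0=(v,-t_0v)$. If $p\in\mathcal O\cap N$ and $\Gamma(p)\to q_0$, then $p$ approaches the line $\ell$, and thus $p\to p_0$. Let $\Omega\subset\bbc^2$ be a small ball centred at $q_0$. By this remark and Lemma \ref{comp} (i), the set $V_+=\Gamma(\mathcal O\cap N)\cap\Omega$ is a closed complex curve in $\Omega\setminus\bbr^2$. Let $V$ be the union of $V_+$ and of its complex conjugate.

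We use a theorem of Alexander \cite{alex}: {\em if $V$ is an analytic subset of $\Omega\setminus\bbr^2$ of pure dimension one, invariant under complex conjugation, then its closure in $\Omega$ is analytic.}

By Step 2, this closure contains $q_0$. Take an irreducible branch through $q_0$. On it $|\im z|\leq|\im\xi|$, so $\xi$ is not constant. The branch thus has an injective parametrization $\xi=v+w^k$, $z=\sum a_mw^m$. As $z$ is real whenever $w^k$ is real, the $a_m$ are real and vanish unless $k$ divides $m$. Hence $k=1$, and the branch is a graph $z=f(\xi)$ with $f$ real analytic.

For $\xi\in\bbh$ near $v$, the point $(x,t)$ defined by $x-t\xi=f(\xi)$ belongs to $\mathcal O$, and it tends to $p_0$ as $\xi\to v$. This gives $f'(v)=-t_0$. Write $f(\xi)=-t_0\xi+f_1(w)$, with $w=\xi-v$ and $f_1(w)=O(w^2)$. Since $(x,t)$ lies strictly above $\ell$,
$$
0>x-v(t-t_0)=\im\bigl(w\overline{f_1(w)}\bigr)/\im w .
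$$
So $f_1\not\equiv0$, and its leading term $aw^m$ satisfies $a\sin((m-1)\vartheta)\geq0$ for all $\vartheta\in(0,\pi)$. Therefore $m=2$ and $a>0$.

Let $g$ be the arc associated with $f$ in Section 3.1. As functions of $\xi$, the height $h(x,t)$ and the quantity $u$ of \eqref{par} have the same differential, and both tend to $0$ at $v$. Hence $h(x,U_g(x,u))=u$ on some $B_r$. By Step 1, $g=\gamma$ near $0$. The convergence $h_n\to h$ now gives $Y\to U_\gamma$ on $B_r\cap\{u\geq u_0\}$, for every $u_0>0$. The remaining entries lie between those of row $1$ and those at depth $u_0$ on the same diagonal.
\eop

\section{The edge at small scales}

A conic is determined by the $4$-jet of an arc $g$ with $g''>0$, and it is an ellipse when $3g''g''''>5g'''^2$. Let $\theta^*$ be the Taylor polynomial of order $3$ of $\gamma$ at $0$. We can fix a constant $A_0$ and a small closed ball $\Theta$ of real polynomials of degree at most $3$, centred at $\theta^*$, with the following property. For every $\theta$ in a neighbourhood of $\Theta$, there is a unique arc of ellipse
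$$
g_\theta(x)=\theta(x)+A_0x^4+O(x^5).
$$
We write $U_\theta,c_\theta$ for $U_{g_\theta},c_{g_\theta}$, and we put $U_\theta=-\infty$ for $u<0$. Adding a constant to $\theta$ adds the same constant to $U_\theta$.

For $P=\sum_{l\leq3}P_lx^l$, put
$$
\|P\|_r=\max_l|P_l|r^l,\qquad
\widehat P(x,y)=\frac12\int_{-1}^1P(x+iwy)\,dw=P(x)-\frac{y^2}6P''(x).
$$
Integrating \eqref{vari} along a segment of parameters, we get on $B_r$
\begin{gather}
U_{\theta+P}-U_\theta=\widehat P(x,c_\theta u^{1/3})+O\bigl((r+\|P\|_1)\|P\|_r\bigr),\label{lin}\\
U_\gamma-U_{\theta^*}=O(r^4).\label{init}
\end{gather}

Let $R_\theta$ be the rectangle whose first row is row $1$ and whose ellipse is that of $g_\theta$. By Lemma \ref{rig} and \eqref{du}, with $\nu_0=C\Lambda/n$, we have near the origin
\begin{equation}\label{quant}
U_\theta(x,u-\nu_0)\leq Y^{R_\theta}_\pm\leq U_\theta(x,u+\nu_0),\qquad|Y^{R_\theta}_\pm-U_\theta|\leq C\nu_0^{2/3}.
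\end{equation}
Let $\nu$ be a large constant multiple of $\nu_0$.

\begin{lem}\label{bar}
Let $Y$ be good, and let $D\subset B_r$ with $r$ small. Let $|a|\leq r^3$, and assume either that $a\geq0$ or that $u>|a|$ on $D\cup\partial D$. In each line below, if the left inequality holds on $\partial D\cap\{u>0\}$, then the right one holds on $D$:
\begin{align*}
Y&\leq U_\theta(x,u+a),& Y&\leq U_\theta(x,u+a+\nu);\\
Y&\geq U_\theta(x,u-a),& Y&\geq U_\theta(x,u-a-\nu);\\
Y&\geq U_\theta(x,u),& Y&\geq U_\theta(x,u)-\nu^{2/3}.
\end{align*}
\end{lem}

\pf
We use (G1) and \eqref{quant}, recalling that $Y=-\infty$ on row $0$ near the origin. Put $m=\lceil n(a+\nu_0)\rceil$. For the first line, take $R=R_\theta-(m,m)$. For the second, take $R=R_\theta+(m,m)$ and the set $D\cap R$; on $D\setminus R$ the conclusion is void. For the third, lower the values of $R_\theta$ by $C\nu_0^{2/3}$.
\eop

We say that $Y$ is {\em $(\theta,r,\varepsilon,k)$-flat} if, on $B_r$,
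\begin{gather*}
U_\theta(x,u-k\nu)-\varepsilon\leq Y\leq U_\theta(x,u+k\nu)+\varepsilon,\\
Y\geq U_\theta(x,u)-\varepsilon-k\nu^{2/3}.
\end{gather*}

\begin{prop}\label{flat}
There are constants $\tau,\eta\in(0,1)$ and $C$ with the following property. Let $Y$ be good and $(\theta,r,\varepsilon,k)$-flat, with $\theta\in\Theta$, $k\leq\log^2n$ and
$$
n\geq1/\eta,\qquad r\leq\eta,\qquad\varepsilon\leq\eta r^3,\qquad\nu\log^2n\leq\eta r\varepsilon .
$$
Then $Y$ is $(\theta+P,\tau r,\tau^{4-\delta}\varepsilon,k+1)$-flat for some $P$ with $\|P\|_r\leq C\varepsilon$.
\end{prop}

\pf
The constants $\tau$ and $C$ are chosen in Step 3 and depend only on $\Theta$. Consider a sequence of counterexamples with $\eta\to0$, along which $c_\theta$ converges to some $c_0$. Put
$$
s=x/r,\qquad y=c_\theta u^{1/3}/r,\qquad v_n=(Y-U_\theta)/\varepsilon .
$$
The cells form a planar lattice in $O=(-1,1)\times(0,c_0)$, whose mesh tends to $0$. By \eqref{du}, $|v_n|\leq1+o(1)$ on compact subsets of $O$.

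\medskip\noindent{\em Step 1: a maximum principle.}

Let $\mathcal F$ be the space of functions $\widehat Q(s,y)+b/y$, where $Q$ is a real polynomial of degree at most $3$ and $b\in\bbr$. By \eqref{lin} and \eqref{du}, every $\varphi\in\mathcal F$ is the locally uniform limit of
$$
\bigl(U_{\theta+\varepsilon Q(\cdot/r)}(x,u+b'\varepsilon r)-U_\theta(x,u)\bigr)/\varepsilon
$$
for a suitable $b'$. The space $\mathcal F$ contains the constants. So Lemma \ref{bar} gives, for any sets of cells $D_n$ in a fixed compact subset of $O$,
\begin{equation}\label{mp}
\max_{D_n}(v_n-\varphi)\leq\max_{\partial D_n}(v_n-\varphi)+o(1),\qquad
\min_{D_n}(v_n-\varphi)\geq\min_{\partial D_n}(v_n-\varphi)-o(1).
\end{equation}

The space $y\mathcal F$ is spanned by $1$ and the functions $\im(s+iy)^l$, $1\leq l\leq4$. It realizes every $2$-jet of a harmonic function at every point of $O$. Indeed, a real cubic and its derivative can take any two complex values at a nonreal point.

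Let $v_*(p)=\liminf_{n\to\infty,\,p'\to p}v_n(p')$. Suppose that $yv_*$ is touched from below by a function with positive Laplacian. Then some $v_*-\varphi$, with $\varphi\in\mathcal F$, has a strict local minimum, which contradicts \eqref{mp} on a small disc. Thus $yv_*$ is superharmonic. The same holds along any subsequence, and for $-v_n$.

\medskip\noindent{\em Step 2: equicontinuity.}

Suppose that along a subsequence, $p_n,p_n'\to p\in O$ and $\lim v_n(p_n)>\lim v_n(p_n')$. Define $v_*$ along this subsequence. Put $m=v_*(p)$ and fix $M$ with $m<M<\lim v_n(p_n)$. Given $\eta'>0$, choose $\rho$ so small that $v_*\geq m-\eta'$ on the disc of centre $p$ and radius $4\rho$.

By \eqref{mp}, the component of $p_n$ in $\{v_n\geq M\}$ leaves the square $p+[-\rho,\rho]^2$. Passing to a further subsequence, we may assume that it contains a path leaving through the right side, the other sides being treated in the same way. We still write $v_*$ and $m$ for the objects attached to the new subsequence. This can only increase them, and $m\leq\lim v_n(p_n')$ still holds. We choose $M>\lim v_n(p_n')$ from the start, so that $M-m$ is bounded below independently of $\eta'$.

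In the rectangle $E=p+(\rho/4,3\rho/4)\times(-3\rho,3\rho)$, the path separates the top sixth $E_+$ from the bottom sixth $E_-$. Let $K_n$ be the union of the components of $E\cap\{v_n<M\}$ which meet $E_+$. Put $\tilde v_n=v_n$ on $K_n$, and $\tilde v_n=M$ on the rest of $E$. Then $\tilde v_n=M$ on $E_-$ and $\tilde v_n\leq v_n$ on $E_+$.

The second inequality of \eqref{mp} holds for $\tilde v_n$ on every closed disc $D\subset E$. Indeed, $M-\varphi$ satisfies the minimum principle on $D$ and dominates $\tilde v_n-\varphi$. This settles the cells of $D\setminus K_n$. For the others, apply \eqref{mp} to $D\cap K_n$, on whose boundary $v_n\geq\tilde v_n$.

Hence $y(\tilde v_*-m+\eta')$ is superharmonic and nonnegative in $E$, and it is at least $y(M-m)$ on $E_-$. It is then at least $c\,y(p)(M-m)$ on a disc of radius $\rho/10$ in the middle of $E_+$. So is $y(v_*-m+\eta')$. The mean value inequality for the latter function at $p$ gives $\eta'\geq c(M-m)$, with an absolute constant $c$. This is absurd for $\eta'$ small.

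\medskip\noindent{\em Step 3: the new polynomial.}

By Steps 1 and 2, a subsequence of $v_n$ converges locally uniformly to a function $v$ such that $|v|\leq1$ and $yv$ is harmonic. By the Schwarz reflection principle, $yv=\im\Phi(s+iy)$, with $\Phi$ holomorphic and real on the real axis. Let $Q$ be the Taylor polynomial of order $3$ of $\Phi'$. Then $\|Q\|_1\leq C$, and $|v-\widehat Q|\leq C|s+iy|^4$ near the origin.

Choose $\tau$ so small that, with $e_0=\tau^{4-\delta}$,
\begin{equation}\label{tay}
|v-\widehat Q|\leq e_0/4\qquad\text{for }|s|\leq3\tau,\quad0<y\leq2c_0\tau .
\end{equation}
Put $P=\varepsilon Q(\cdot/r)$. For any fixed $y_0>0$, \eqref{lin} and \eqref{tay} give the required inequalities on $B_{\tau r}\cap\{y\geq y_0\}$.

\medskip\noindent{\em Step 4: the first rows.}

For $|s_0|\leq\tau$, put $Q_\pm=Q\pm\bigl(e_0/2+A(s-s_0)^2\bigr)$ and $P_\pm=\varepsilon Q_\pm(\cdot/r)$. Then
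$$
\widehat Q_\pm=\widehat Q\pm\bigl(e_0/2+A(s-s_0)^2-Ay^2/3\bigr).
$$
Choose $A$ with $A\tau^2\geq2+\sup_O|\widehat Q|$, and then $y_0<c_0\tau$ with $Ay_0^2\leq e_0/4$. Let $D=\{|s-s_0|\leq\tau,\ 0<y\leq y_0\}$. On $\partial D\cap\{u>0\}$ we have
$$
U_{\theta+P_-}(x,u-k\nu)\leq Y\leq U_{\theta+P_+}(x,u+k\nu),\qquad Y\geq U_{\theta+P_-}-k\nu^{2/3}.
$$
On the side $y=y_0$, this follows from \eqref{tay} and \eqref{lin}. On the lateral sides, where $\pm\widehat Q_\pm\geq2$, it follows from flatness and \eqref{lin}.

By Lemma \ref{bar}, these inequalities hold in $D$ with $k+1$ in place of $k$. At $s=s_0$ we have $|\widehat Q_\pm-\widehat Q|\leq e_0/2$, so \eqref{lin} gives the required inequalities there. All the estimates are uniform in $s_0$. Thus the tableaux of our subsequence eventually satisfy the conclusion, a contradiction.
\eop

\section{Asymptotic results}

\subsection{Proof of Theorem 2}

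{\em Iteration.} Fix a small $r_0$. By Proposition \ref{macro} and \eqref{init}, for $n$ large, every good tableau is $(\theta^*,r_0,r_0^{4-\delta},0)$-flat. We apply Proposition \ref{flat} repeatedly, with $r=\tau^kr_0$ and $\varepsilon=r^{4-\delta}$. The increments satisfy $\|P\|_1\leq Cr^{1-\delta}$, so the polynomials stay within $Cr_0^{1-\delta}$ of $\theta^*$.

Among these values of $r$, choose
$$
r_1\asymp n^{-1/6+\delta},\qquad r_2\asymp n^{-1/6-\delta}.
$$
The iteration is valid down to $r_2$, since $k=O(\log n)$ and $\nu\log^2n\leq n^{-1+15\delta}=o(r_2^5)$. Let $\theta_1(Y)$ and $\theta_2(Y)$ be the polynomials obtained at these two scales. The corresponding errors are $\varepsilon_1=O(n^{-2/3+5\delta})$ and $\varepsilon_2=o(n^{-2/3})$, and $\|\theta_2(Y)-\theta_1(Y)\|_{r_2}\leq C\varepsilon_1$.

\medskip\noindent
{\em A first concentration estimate.} Consider the four boxes
$$
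E_l=\{lr_1/4\leq x<(l+1)r_1/4,\ r_1^3/2\leq u\leq r_1^3\},\qquad0\leq l\leq3 .
$$
Each contains at least $cn^2r_1^4$ cells. The average of $\widehat P$ over $u$ is a polynomial in $x$ with the same leading term as $P$. A nonzero polynomial of degree at most $3$ cannot have mean zero on four disjoint intervals. So, by scaling and \eqref{lin}, if $r_0$ is small,
$$
\|P\|_{r_1}\leq C\max_l\bigl|\text{average of }U_{\theta+P}-U_\theta\text{ over }E_l\bigr|
$$
whenever $\theta$ and $\theta+P$ are within $Cr_0^{1-\delta}$ of $\theta^*$. By (G2) and \eqref{du}, any two good tableaux $Y,Y'$ thus satisfy
$$
\|\theta_1(Y)-\theta_1(Y')\|_{r_1}\leq C\Bigl(\varepsilon_1+\frac{n^{-1+15\delta}}{r_1}+\frac{\sqrt\Lambda}{nr_1^2}\Bigr)\leq Cn^{-2/3+5\delta}.
$$
The same bound follows for $\|\theta_2(Y)-\theta_2(Y')\|_{r_2}$.

Fix a good $Y'$ and put $\bar\theta=\theta_2(Y')$. Let $r_3=n^{-1/3+22\delta}$. On $B_{2r_3}$, the nonconstant part of $\theta_2(Y)-\bar\theta$ contributes $O(n^{-2/3+5\delta}r_3/r_2)=o(n^{-2/3})$ in \eqref{lin}. Hence every good $Y$ is
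\begin{equation}\label{fl}
\bigl(\bar\theta+a(Y),\ r_3,\ o(n^{-2/3}),\ O(\log n)\bigr)\text{-flat},
\end{equation}
for a constant $a(Y)=O(n^{-2/3+5\delta})$.

\medskip\noindent
{\em Removing the random shift.} The bound on $a(Y)$ exceeds the scale $n^{-2/3}$, but it fails only with probability $e^{-\Lambda/2}$. Lemma \ref{ber} turns this into a better bound on the variance.

Put $t_*=U_{\bar\theta}(0,r_3^3/2)$ and $H=H(0,t_*)$. For $u\asymp r_3^3$ we have $\partial_uU_{\bar\theta}\asymp1/r_3$. So \eqref{fl} gives, for good $Y$,
$$
|H-nr_3^3/2|\leq Cn^{27\delta},\qquad a(Y)=t_*-U_{\bar\theta}(0,H/n)+o(n^{-2/3}).
$$
By Lemma \ref{ber} with $K=\Lambda/2$, we get $\var H\leq Cn^{40\delta}$. Now $n^{20\delta}/(nr_3)=n^{-2/3-2\delta}$. So there are deterministic $a_n$ such that $n^{2/3}(a(Y)-a_n)\to0$ in probability.

Therefore, with probability tending to $1$, \eqref{fl} holds with the deterministic polynomial $\theta_n=\bar\theta+a_n$. Letting $r_0$ tend to $0$ slowly, we may assume that $\theta_n\to\theta^*$.

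\medskip\noindent
{\em Comparison with two rectangles.} Fix $\eta>0$ and put
$$
P=\eta n^{-2/3}+n^{-33\delta}x^2,\qquad D=\{|x|\leq r_3/2,\ 0<u\leq n^{-1+48\delta}\}.
$$
Let $Y^\pm$ be uniform on the rectangles $R_{\theta_n\pm P}$, independently of $Y$. We apply \eqref{lin} with $r=\max(|x|,u^{1/3})$. This gives, on $D\cup\partial D$,
$$
\pm(U_{\theta_n\pm P}-U_{\theta_n})=(\eta+o(1))\,n^{-2/3}+(1+o(1))\,n^{-33\delta}x^2 .
$$
On the bottom side of $D$, the shifts in $u$ in \eqref{fl} and \eqref{quant} cost $O(n^{-1+15\delta}u^{-1/3})=o(n^{-2/3})$. On the lateral sides, all the errors are $O(n^{-2/3+10\delta})$, whereas $n^{-33\delta}x^2\asymp n^{-2/3+11\delta}$. On row $0$ the three tableaux equal $-\infty$.

Thus $Y^-\leq Y\leq Y^+$ on $\partial D$ with probability tending to $1$. By Proposition \ref{good} (ii), the joint distribution function of $(Y_{i,i})_{i\leq k}$ lies between those of $(Y^+_{i,i})_{i\leq k}$ and $(Y^-_{i,i})_{i\leq k}$, up to $o(1)$.

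The latter are the smallest points of ensembles \eqref{jac} in which the number of points and the exponent $A$ are of order $n$. We use the soft edge theorem of Holcomb and Moreno Flores \cite{hol}. In this regime, if $t_-<t_+$ are the roots of $\Delta(x,\cdot)$ and $t_1<t_2<\ldots$ are the points, it states that
$$
\left(\frac{n^2(a+b)^2(t_+-t_-)}{4t_-^2(1-t_-)^2}\right)^{1/3}(t_--t_i)_{i\leq k}\stackrel{law}{\to}(A_i)_{i\leq k}.
$$
Comparing the definition of $h^R$ with \eqref{du} shows that the prefactor is $n^{2/3}/\sigma_g$, where $g$ is the lower arc recentred at $x$. This form of the statement is invariant under a change of $[\alpha,\beta]$. Hence $n^{2/3}(\theta_n(0)-Y^\pm_{i,i})/\sigma$ converges to $A_i\mp\eta/\sigma$, jointly in $i\leq k$. As $\eta$ is arbitrary,
\begin{equation}\label{conv}
\left(n^{2/3}\,\frac{\theta_n(0)-Y_{i,i}}\sigma\right)_{i\leq k}\stackrel{law}{\to}(A_i)_{i\leq k}.
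\end{equation}

\medskip\noindent
{\em Back to integer entries.} Each $Y_{i,i}$ is a coordinate of a uniform point of a convex body, so its law is log-concave. A tight family of log-concave laws has uniformly exponential tails. Hence all moments converge in \eqref{conv}, and we may centre each coordinate by its expectation.

Let $N=|S_n|$, which is of order $n^2$ by Proposition \ref{macro}. As in \cite{mar}, we can take $Y_\omega=Z_{X_\omega}$, where $Z_1<\ldots<Z_N$ are uniform order statistics independent of $X$. Then $Y_\omega-X_\omega/(N+1)$ has mean zero and is $O(1/n)$ in every $L^p$. Theorem 2 follows.
\eop

\subsection{Proof of Theorem 3}

In this subsection, $x$ stands for $j/n$. Take a subsequence along which \eqref{prof} holds on $(0,b)$, and a sequence of good tableaux. Put
$$
y_0(x)=Y_{1,\floor{nx}},\qquad y_\varepsilon(x)=Y_{\floor{\varepsilon n},\floor{nx}}\quad(0<\varepsilon\leq a).
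$$
These functions equal $1$ at $x_{\max}=(m_n+1)/n$. By (G2), $y_0\to\gamma$ at the continuity points of $\gamma$.

Apply (G1) to rectangles contained in row $1$, whose entries are uniform order statistics. This shows that $\gamma$ is convex. Apply it next to a small square at the corner $(1,1)$, with values in $[0,1]$. This shows that $\gamma(x)=O(x^2)$ as $x\to0$.

Moreover, $\gamma>0$. Indeed, suppose that $\gamma(x)=0$. By (G3), $y_a(x/2)\geq\beta$ for some fixed $\beta\in(0,1)$. Let $x'$ be the first column at which $y_0\geq\beta$, so that $x<x'\leq x_{\max}$. Consider the rectangle with rows $1,\ldots,\floor{an}$, columns between $x/2$ and $x'$, and values in $[0,\beta]$. Applying (G1) to this rectangle without its last row gives $\gamma(3x/4)>0$, a contradiction.

Suppose now that $\gamma$ equals an affine function $\ell$ on a maximal interval with endpoints $x_1<x_2\leq b$. By the above, $x_1>0$ and $\ell$ has positive slope. Put $x_3=(x_1+x_2)/2$. Below, $\varepsilon$ is small with respect to all fixed lengths, and then $n$ is large.

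We use thin rectangles. Let $\chi$ be affine with slope close to that of $\ell$. Let $R$ have the rows $1,\ldots,\floor{\varepsilon n}$, the columns strictly between $x'$ and $x''$, and values in $[\chi(x'),\chi(x'')]$. By Lemma \ref{rig}, applied to $R$ and to its rotation by a half-turn, and by \eqref{ell},
\begin{equation}\label{thin}
|Y^R_\pm-\chi|\leq w:=C_0\sqrt{\varepsilon(x''-x')}\quad\text{on }R.
\end{equation}
For fixed $0<s\leq(x''-x')/2$, we also have
\begin{equation}\label{bulge}
Y^R_+\leq\chi-c_0\sqrt{\varepsilon s}\quad\text{on row $1$ at }x'+s .
\end{equation}
Applying (G1) to $R$ without its last row, we obtain:

\medskip\noindent
$(*)$ If $y_0\geq\chi$ at $x'$ and at $x''$, and $y_0<\chi-w$ somewhere in between, then $y_\varepsilon<\chi+w$ somewhere in between.
\medskip

Fix a small $l>0$ and a large constant $K$. Let $x_-<x_1$ be the point at which $\gamma-\ell=K\sqrt{\varepsilon l}$. Then $x_->x_1-l$ for $\varepsilon$ small. Let $\chi$ be the chord of $y_0$ on $[x_-,x_1+l]$. At $x_1+l/2$ we have $\chi-y_0\geq K\sqrt{\varepsilon l}/5>w$. So $(*)$ gives a point $x_4$ such that
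$$
|x_4-x_1|\leq l,\qquad y_\varepsilon(x_4)\leq\ell(x_4)+C_1\sqrt{\varepsilon l},
$$
where $C_1$ does not depend on $l$.

Next, there is a point $x_5\in[x_3,x_{\max}]$ such that
$$
y_\varepsilon(x_5)\leq\ell(x_5)+C_2\sqrt\varepsilon,\qquad y_0\leq\ell+C_2\sqrt\varepsilon\ \text{ on }[x_3,x_5].
$$
Indeed, if $y_0\leq\ell+K\sqrt\varepsilon$ on $[x_3,x_{\max}]$, take $x_5=x_{\max}$. Otherwise, let $x_+$ be the first column at which this inequality fails, so that $x_+\geq x_2-o(1)$. Let $\chi$ equal $y_0$ at $x_3$ and $\ell+K\sqrt\varepsilon$ at $x_+$. For $K$ large, $\chi-y_0>w$ at $(x_3+x_2)/2$, and $(*)$ gives $x_5$.

Finally, take the thin rectangle $R$ between $x_4$ and $x_5$, with
$$
\chi(x)=\ell(x)+C_1\sqrt{\varepsilon l}+K'\sqrt\varepsilon\,(x-x_4).
$$
Here $K'$ is independent of $l$, and so large that $\chi-w\geq\ell+C_2\sqrt\varepsilon$ on $[x_3,x_5]$. Let $D$ be $R$ deprived of the cells of row $1$ to the right of $x_3$. Then $Y\leq Y^R_-$ on $\partial D$, by \eqref{thin} and because $x_3<b$. By (G1) and \eqref{bulge},
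$$
y_0(x_4+s)\leq\ell(x_4+s)+\sqrt\varepsilon\,\bigl(C_1\sqrt l+K's-c_0\sqrt s\bigr).
$$
Choose $s$ small, and then $l$ much smaller. The last bracket is negative and $x_4+s\in(x_1,x_3)$. This contradicts $y_0\to\ell$ on $[x_1,x_3]$. So $\gamma$ is strictly convex.

By Helly's theorem, every subsequence has a further subsequence satisfying \eqref{prof}. The remaining assertions therefore follow from Theorem 2.
\eop

\subsection{Proof of Theorem 1}

Transposition preserves the uniform measure. So does the half-turn combined with $X\mapsto|S_n|+1-X$. We may thus assume that $p$ lies on a northern side of $S$. After a translation, this side lies on a block of $n$ identical rows and starts at their left end. So Theorem 3 applies, and Theorem 2 holds along subsequences.

For dilations of a fixed shape, $h_n(\cdot,0)$ and $h_n(\cdot,1)$ converge. By Lemma \ref{app}, the function $h$ does not depend on the subsequence. By Step 1 of Section 3.3, neither does $\gamma$. Theorem 1 follows, with $r(p)=-1/(\sigma|S|)$ on the northern sides.
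\eop

\section{Concluding remarks}

The comparison of Section 5.1 holds on the whole window $D$, which contains far more than $n^{2/3}$ diagonals. It therefore reduces the joint law of several diagonals to the case of a rectangle. One expects the Airy line ensemble there; see \cite{hxx} for corners processes. We have stated only what follows from the soft edge of a single Jacobi ensemble.

As in \cite{mar}, the entries are centred by their expectations. Under the hypotheses of Theorem 2, the limit profile cannot serve as a centring, since no rate is assumed in \eqref{prof}. For a polygon it should be accurate up to $o(n^{4/3})$, but we have not proved this.

Our argument says nothing about the corners of the shape, nor about the cusps of the arctic curve which can appear near reflex corners \cite{bor}. Treating them in the same way would require a larger family of barriers than the ellipses.

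\end{document}
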